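\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\cnt}{count}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\size}{size}

\title{When Shattering Counts --- Nearest Neighbors\\ in Bounded VC Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cost of approximate nearest-neighbor search is shown to be governed by the VC dimension of the data. For $n$ points of VC dimension $d$, in a Hamming or $\ell_p$ space of any dimension, we answer arbitrary $(1+\eps)$-approximate nearest-neighbor queries with overhead $(1/\eps)^{O(d)}$ times a polylogarithm. That is, the space and preprocessing time exceed the size of the input by this factor, and the query time exceeds the size of the query by the same factor. Under the Orthogonal Vectors Conjecture, the exponent is optimal up to a constant. One always has $d\le\log n$, and for fixed $\eps$ the overhead is subpolynomial as soon as $d=o(\log n)$. We also obtain algorithms for minimum spanning trees, furthest neighbors, exact search with $k$ mismatches, and the crossing metric of hyperplanes.
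\end{abstract}

%----------------------------------------------------------------
\section{Introduction}

Given a set $P$ of $n$ vectors in $\{0,1\}^m$, its \emph{VC dimension} is the largest number of coordinates on which the vectors exhibit all possible patterns. For real vectors one first compares each coordinate with a threshold of one's choice; this version is also called the pseudo-dimension. The VC dimension never exceeds $\log n$, and it is often much smaller. It is at most $k$ for points in a $k$-dimensional flat, and for $k$-sparse vectors. It is bounded for the adjacency vectors of disk graphs, or of graphs with no $K_{k,k}$. It is also bounded whenever the coordinates are semi-algebraic functions, of bounded complexity, of a few hidden parameters. We ask whether a small VC dimension, and nothing else, makes proximity problems easy.

The question is suggested by the work of Har-Peled and Indyk \cite{HI00} on the \emph{crossing metric}, in which the distance between two points is the number of given hyperplanes separating them. They observed that this is a Hamming metric arising from a range space of bounded VC dimension. For lines in the plane they $(1+\eps)$-approximated the minimum spanning tree (MST) in near linear time, by walking in the arrangement. For other problems, and in higher dimensions, they used a general algorithm for Hamming space. That algorithm makes no use of the VC dimension, and takes about $n^{1/(1+\eps/2)}$ time per nearest-neighbor query.

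Such bounds are typical in high dimensions. For small $\eps$, the known data structures have either nearly linear query time or a size that is a large power of $n$ \cite{IM98,KOR00,AR15,ALRW17}, and Rubinstein \cite{Rub18} showed that this is conditionally unavoidable. Near linear size together with logarithmic query time is known in fixed dimension \cite{AMNSW98} and in fixed doubling dimension \cite{KL04,HM06}. These results do not apply here. For example, the $n$ unit vectors form a planar crossing metric of VC dimension $1$ and doubling dimension $\log n$. VC dimension has been used to get polynomial savings in range searching \cite{CW89} and in matrix-vector multiplication \cite{ABM25}, and to prove lower bounds for indexing schemes \cite{Pes10}. We know of no earlier nearest-neighbor structure with subpolynomial overhead for data of VC dimension $d$, even for $d=2$.

We prove three results.\footnote{The \emph{size} of a vector is one plus its number of nonzero entries. The input size $N$ is $m$ plus the total size of the points. A data structure has \emph{overhead} $\Lambda$ if its expected space and preprocessing time are $O(\Lambda N)$, and a query $q$ takes $O(\Lambda\size(q))$ expected time. ``With high probability'' means with probability $1-n^{-a}$, for any prescribed constant $a$. Logarithms are binary, $d\ge1$, and $0<\eps\le1/2$.}
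\begin{itemize}
\item For data of VC dimension $d$ in Hamming space, or in $\ell_p$ for any fixed $1\le p<\infty$, $(1+\eps)$-approximate nearest-neighbor search has overhead $(1/\eps)^{O(d)}$, up to a polylogarithmic factor whose degree does not depend on $d$ (Theorem~\ref{thm:main}). Nothing is assumed about the queries, and no geometric representation of the data is needed. The same factor suffices for furthest neighbors and for the MST.

For \emph{exact} Hamming search within distance $k$, the overhead is $\binom{k+d}{k}^{O(1)}$ times a polylogarithm (Theorem~\ref{thm:exact}). This is polynomial in $k$ for fixed $d$. The bound of Cole, Gottlieb and Lewenstein \cite{CGL04} for general data has a factor $O(\log n)^k/k!$.

\item The crossing metric of $n$ points and $n$ hyperplanes in $\RR^d$ supports dynamic $(1+\eps)$-approximate nearest-neighbor search in polylogarithmic time per operation, for fixed $d$ and $\eps$ (Theorem~\ref{thm:crossing}). This replaces the $n^{1/(1+\eps/2)}$ of \cite{HI00}, with essentially the same preprocessing time. Minimum weight bipartite matching can be $(1+\eps)$-approximated within this preprocessing time.

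\item Under the Orthogonal Vectors Conjecture, $(1/\eps)^{O(d)}$ cannot be improved to $(1/\eps)^{o(d)}$ (Theorem~\ref{thm:lower}). Moreover, $o(\log n)$ is the threshold. For $d=o(\log n)$ our overhead is $n^{o(1)}$ for every fixed $\eps$. For $d=\kappa\log n$, however small the constant $\kappa>0$, there is a fixed $\eps$ that requires nearly linear query time.
\end{itemize}

The algorithm has three steps. First, we hash the query to a cluster that contains its nearest neighbor, and whose radius is within a constant factor of the distance between the two. This succeeds with probability $2^{-O(d)}$, regardless of $n$. Second, we subtract the center of the cluster and sample, which turns each point into a set of $d/\eps^{O(1)}$ elements. By the Sauer--Shelah lemma, these sets meet the query set in only $(1/\eps)^{O(d)}$ different ways. Third, we list these intersections without scanning the points, and test one point for each.

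Hashing by sampled coordinates is due to Indyk and Motwani \cite{IM98}, and recentering is a standard tool of data-dependent hashing \cite{AR15}. Our analysis of the first step is related to the arguments that remove the logarithmic factor from the sample complexity of learning \cite{BLL09,Han16}.

Section~\ref{sec:traces} solves the listing problem, and Section~\ref{sec:ann} builds the nearest-neighbor structure on top of it. Section~\ref{sec:crossing} treats the crossing metric, and Section~\ref{sec:lower} contains the lower bound. We close with some open problems in Section~\ref{sec:conc}.

%----------------------------------------------------------------
\section{Listing the Traces of a Family of Small Sets}
\label{sec:traces}

Throughout this section, $X_1,\dots,X_n$ are sets of at most $K$ elements each, not necessarily distinct, from an ordered universe of arbitrary size.

\begin{defn}
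The \emph{traces} of the family on a set $Q$ are the sets $X_i\cap Q$. The \emph{VC dimension} of the family is the largest cardinality of a set all of whose subsets are traces on it.
\end{defn}

We assume that the VC dimension is at most $d$. By the Sauer--Shelah lemma \cite{Sau72}, the number of traces on a set of $k$ elements is then at most
\[
\Phi(k)=\sum_{i\le d}\binom ki\le\bigl(e(1+k/d)\bigr)^d .
\]
We call a quantity \emph{small} if it is at most $(K\,\Phi(K)\log n)^{O(1)}$, with an absolute constant in the exponent. Our aim is to list the traces on a query set in small time.

Drange et al.\ \cite{DGMR23} count traces by storing, for every subset of every $X_j$, the number of its supersets, and then applying M\"obius inversion. This costs $2^K$ per set. Storing only the intersections of members of the family does not help: the sets $\{1,\dots,K\}\setminus\{i\}$ have VC dimension $1$ and about $2^K$ intersections. We use the same inversion, but store only certain intersections of \emph{two} members.

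\begin{defn}
For a set $T$, let $\first(T)$ be the least $i$ with $T\subseteq X_i$, or $\infty$ if there is none. An index $i$ is a \emph{leader} of a set $Q$ if $i=\first(X_i\cap Q)$.
\end{defn}

\begin{lemma}\label{lem:leaders}
A set $Q$ has at most $\Phi(|Q|)$ leaders. If $T\subseteq Q$ and $\first(T)<\infty$, then $\first(T)$ is a leader of $Q$.
\end{lemma}

\begin{proof}
A leader is determined by its trace on $Q$, which gives the first claim. If $i=\first(T)$, then $T\subseteq X_i\cap Q\subseteq X_i$. Hence $i=\first(T)\le\first(X_i\cap Q)\le i$.
\end{proof}

The data structure is the following. For $j=1,\dots,n$, and for every leader $i$ of $X_j$, we \emph{register} $j$ at the set $S=X_i\cap X_j$. This means that we:
\begin{itemize}
\item add $S$ to a list $H_i$, unless it is there already;
\item increment a counter $\cnt(S)$; and
\item set $\nxt(S,e)=j$ for each $e\in X_j\setminus S$, unless this entry is already defined.
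\end{itemize}
Note that $S$ determines $i$, as $i=\first(S)$. The entries are kept in balanced search trees. Each $j$ is registered at most $\Phi(K)$ times. Each list $H_i$ has at most $\Phi(K)$ members, because they are traces on $X_i$.

\begin{lemma}\label{lem:supersets}
Given a set $T$ with $|T|\le K$, one can compute $\first(T)$, and the number of indices $j$ with $T\subseteq X_j$, in small time.
\end{lemma}

\begin{proof}
Suppose that $i=\first(T)<\infty$ is known, and let $H=\{S\in H_i: S\supseteq T\}$. If $T\subseteq X_j$, then $i$ is a leader of $X_j$ by Lemma~\ref{lem:leaders}. So $j$ is registered at exactly one member of $H$, namely $X_i\cap X_j$. Conversely, if $j$ is registered at a member of $H$, then $T\subseteq X_j$. The required number is therefore $\sum_{S\in H}\cnt(S)$. For the same reason, for any element $e$,
\[
\first(T\cup\{e\})=
\begin{cases}
i&\text{if } e\in X_i,\\
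\min_{S\in H}\nxt(S,e)&\text{otherwise,}
\end{cases}
\]
where undefined entries count as $\infty$. We start from $\first(\emptyset)=1$ and add the elements of $T$ one at a time. If we reach $\infty$, the count is zero.
\end{proof}

\begin{lemma}\label{lem:list}
Given a set $Q$ with $|Q|\le K$, one can list the traces on $Q$ in small time. The data structure can be built in small time per set.
\end{lemma}

\begin{proof}
We add the elements of $Q$ one at a time, starting from the empty set. Suppose that the traces on $Q'$ are known. Every trace on $Q'\cup\{e\}$ has the form $T$ or $T\cup\{e\}$, with $T$ a trace on $Q'$. This gives a list $\mathcal C$ of at most $2\Phi(K)$ candidates. For $T\in\mathcal C$, let $n_T$ be the number of indices whose trace on $Q'\cup\{e\}$ is $T$. Then
\[
|\{j:T\subseteq X_j\}|=\sum_{T'\in\mathcal C,\ T'\supseteq T}n_{T'} .
\]
Lemma~\ref{lem:supersets} provides the left sides. We solve for the numbers $n_T$ in order of decreasing $|T|$, and keep the candidates with $n_T>0$.

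To build the structure, insert the sets in order. The leaders of $X_j$ are at most $j$ and do not depend on later sets. Thus, before $X_j$ is inserted, we hold the structure for $X_1,\dots,X_{j-1}$. We use it to list their traces $T$ on $X_j$. By Lemma~\ref{lem:leaders}, the values $\first(T)$ are exactly the leaders of $X_j$ that are smaller than $j$. The index $j$ itself is a leader if and only if $X_j$ is not among the listed traces. We can now register $j$.
\end{proof}

We shall also need a best representative of each trace.

\begin{theorem}\label{thm:traces}
Consider $n$ weighted sets of at most $K$ elements each, of VC dimension at most $d$. One can preprocess them in $n\,(K\Phi(K)\log n)^{O(1)}$ time so that, given any set $Q$ with $|Q|\le K$, one can report in $(K\Phi(K)\log n)^{O(1)}$ time every trace on $Q$, together with a lightest set having this trace. The algorithm is deterministic and does not need to know $d$.
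\end{theorem}

\begin{proof}
Sort the sets by weight and place them at the leaves of a balanced binary tree. At each node, build the structure of Lemma~\ref{lem:list} for the sets below it. List the traces at the root. For each of them walk down the tree, going left whenever the trace occurs in the left child.
\end{proof}

%----------------------------------------------------------------
\section{Approximate Nearest Neighbors}
\label{sec:ann}

Fix $1\le p<\infty$, and write $\nrm\cdot$ for the $\ell_p$ norm. Hidden constants may depend on $p$. Let $P\subseteq\{-U,\dots,U\}^m$ be a set of $n$ points; its diameter is at most $\Delta=2Um$. Hamming space is the case of binary vectors with $p=1$. We work in the real RAM, with random reals and $p$-th powers.

\subsection{From Vectors to Sets}

\begin{defn}
Let $\Omega=\{1,\dots,m\}\times\RR$. For $u\in\RR^m$, let $G(u)=\{(i,t)\in\Omega: t<u_i\}$. The \emph{VC dimension} of $P$ is that of the family $\{G(x):x\in P\}$.

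Let $E(u)=G(u)\sd G(0)$; on the $i$-th line of $\Omega$, this is the interval between $0$ and $u_i$. Let $\mu$ be the measure on $\Omega$ with density $p|t|^{p-1}$ on every line, so that $\mu(E(u))=\nrm u^p$.
\end{defn}

For binary vectors this is the usual VC dimension. From now on, $d$ is a given upper bound on the VC dimension of $P$. Neither shifting the lines of $\Omega$, nor taking the symmetric difference with a fixed set, changes the VC dimension. Hence, for fixed $c$ and $x$, the families $\{E(y-c):y\in P\}$ and $\{E(x-c)\sd E(y-c):y\in P\}$ have VC dimension at most $d$.

The next two lemmas are standard. The first gives the usual estimates for the Mazur map.

\begin{lemma}\label{lem:mazur}
For $u,v\in\RR^m$,
\[
2^{1-p}\nrm{u-v}^p\le\mu(E(u)\sd E(v))\le p\,(\nrm u+\nrm v)^{p-1}\nrm{u-v}.
\]
\end{lemma}

\begin{proof}
On the $i$-th line, the set is the interval between $u_i$ and $v_i$. Among intervals of length $\ell$, the one centered at $0$ has the least measure, namely $2(\ell/2)^p$. This gives the lower bound. The measure of the interval is also at most $p(|u_i|+|v_i|)^{p-1}|u_i-v_i|$. Summing over $i$, and applying the inequalities of H\"older and Minkowski, gives the upper bound.
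\end{proof}

A \emph{sample of rate $\lambda$} is a Poisson process $R$ on $\Omega$ with intensity $\lambda\mu$. It has $\lambda\mu(A)$ points in a set $A$ in expectation, and it misses $A$ with probability $e^{-\lambda\mu(A)}$. Its restrictions to disjoint sets are independent.

\begin{lemma}\label{lem:net}
There is an absolute constant $c_0$ with the following property. Let $\mathcal Z$ be a finite family of measurable subsets of $\Omega$, of VC dimension at most $d$. Let $\mu(A)\le M$, $0<\delta\le1/2$, and $j\ge1$. Then, with probability at least $1-2^{-j}$, a sample of rate
\[
\lambda(M,\delta,j)=c_0\,\frac{d\log(1/\delta)+j}{\delta M}
\]
meets every set $Z\cap A$, $Z\in\mathcal Z$, whose measure exceeds $\delta M$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(M,\delta,j)$. Extend $A$ to measure exactly $M$ by a dummy part lying in no member of $\mathcal Z$. The sample has at least $\lambda M/2$ points in the extended set, except with probability $e^{-\lambda M/8}\le2^{-j-1}$. Given their number, the points are independent with distribution $\mu/M$. By the $\eps$-net theorem \cite{HW87,BEHW89}, $O((d\log(1/\delta)+j)/\delta)$ such points meet all the sets of probability exceeding $\delta$, except with probability $2^{-j-1}$.
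\end{proof}

\subsection{Finding a Nearby Center}

Let $\delta_0=2^{-2p-1}$ and $\beta=p\,3^{p-1}/\delta_0$. The procedure of Figure~\ref{fig:cluster} repeatedly halves the radii of the clusters. It ends with disjoint clusters, each lying within distance $\rho$ of its center. The essential rule is that a new center is chosen as close as possible to the old one.

\begin{figure}[tb]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{Algorithm} \texttt{Cluster}$(P,\rho)$

\smallskip
Let $J\ge1$ be the least integer with $2^J\rho\ge\Delta$.\\
Start with the single cluster $P$, centered at any of its points.\\
\textbf{For} $j=J,J-1,\dots,1$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Let $\rho_j=2^j\rho$. Draw a new sample $R_j$ of rate $\lambda(\rho_j^p,\delta_0,j)$.
\item Split each cluster, with center $c$, according to the \emph{key} $E(y-c)\cap R_j$ of its points $y$.
\item In each part, take a point closest to $c$ as the new center. Discard the points at distance more than $\rho_j/2$ from the new center.
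\end{enumerate}
\end{minipage}}
\caption{Computing the clusters.}
\label{fig:cluster}
\end{figure}

A query $q$ is \emph{routed} through this hierarchy. At level $j$, in a cluster with center $c$, it moves to the part with key $E(q-c)\cap R_j$. The routing fails if $\nrm{q-c}>2\rho_j$ or if there is no such part. It also fails if $q$ ends at distance more than $2\rho$ from the final center.

\begin{lemma}\label{lem:cluster}
Let $x\in P$ and $q\in\RR^m$ satisfy $\nrm{q-x}\le r$, and let $\rho\ge\beta r$. With probability at least $\frac14\exp(-O(dr/\rho))$, the query $q$ is routed to a final cluster that contains $x$.
\end{lemma}

\begin{proof}
Fix the samples above level $j$, and suppose that $q$ has reached a cluster containing $x$. Its center $c$ satisfies $\nrm{x-c}\le\rho_j$ and $\nrm{q-c}\le2\rho_j$. Put $A=E(x-c)$ and $D=A\sd E(q-c)$. By Lemma~\ref{lem:mazur},
\[
\mu(D)\le p(3\rho_j)^{p-1}r\le\delta_0\rho_j^p .
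\]
Consider two events:
\begin{enumerate}
\item[(i)] $R_j$ misses $D$;
\item[(ii)] $R_j$ meets every set $(A\setminus D)\setminus E(y-c)$, $y\in P$, whose measure exceeds $\delta_0\rho_j^p$.
\end{enumerate}
The first has probability at least $\exp(-O((d+j)r/\rho_j))$. The second has probability at least $1-2^{-j}$, by Lemma~\ref{lem:net} applied to $A\setminus D$. They depend on disjoint parts of $\Omega$, and so are independent.

Suppose that both occur. By (i), $q$ and $x$ have the same key. Let $c'$ be the center of their part, and let $A'=E(c'-c)$. Since $c'$ has the same key as $x$, the sample misses $A\setminus A'$. By (ii),
\[
\mu(A\setminus A')\le\delta_0\rho_j^p+\mu(D)\le2\delta_0\rho_j^p .
\]
The choice of $c'$ gives $\mu(A')\le\mu(A)$, that is, $\mu(A'\setminus A)\le\mu(A\setminus A')$. By Lemma~\ref{lem:mazur},
\[
\nrm{x-c'}^p\le2^{p-1}\mu(A\sd A')\le2^{p+1}\delta_0\rho_j^p=(\rho_j/2)^p .
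\]
Thus $x$ is not discarded, and $q$ and $x$ reach the next level together. The probability that this happens at every level is at least
\[
\prod_{j\ge1}(1-2^{-j})\cdot\exp\Bigl(-O\Bigl(\frac r\rho\sum_{j\ge1}\frac{d+j}{2^j}\Bigr)\Bigr)\ge\frac14\exp(-O(dr/\rho)).
\]
In that case, $q$ ends within distance $\rho+r\le2\rho$ of the final center.
\end{proof}

\subsection{Searching Inside a Cluster}

Place the origin at the center of a cluster. The distance from a query $v$ to a point $u$ is determined by $\nrm u$, which is known in advance, and by
\[
g_v(u)=\nrm{v-u}^p-\nrm u^p .
\]
For $0<\eta\le1/2$, define the \emph{window} of $v$ to be $W(v)=E(v/\eta)\cup E(-v/\eta)$. We show that $g_v(u)$ essentially depends only on the part of $E(u)$ inside the window.

\begin{lemma}\label{lem:window}
Let $\nrm u,\nrm{u'}\le\rho$ and $\nrm v\le2\rho$. If $\mu\bigl((E(u)\sd E(u'))\cap W(v)\bigr)\le(\eta\rho)^p$, then $|g_v(u)-g_v(u')|=O(\eta\rho^p)$.
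\end{lemma}

\begin{proof}
Obtain $\bar u$ from $u$ by clipping each coordinate $u_i$ to $[-|v_i|/\eta,\,|v_i|/\eta]$, and define $\bar u'$ likewise. Then $E(\bar u)=E(u)\cap W(v)$, and similarly for $u'$. So $\nrm{\bar u-\bar u'}\le2\eta\rho$, by Lemma~\ref{lem:mazur}. All the norms in $g_v(\bar u)$ and $g_v(\bar u')$ are at most $3\rho$, and hence
\[
|g_v(\bar u)-g_v(\bar u')|\le2p(3\rho)^{p-1}\cdot2\eta\rho .
\]
For a real number $a$ with $|v_i|\le\eta|a|$, the mean value theorem gives
\[
\bigl|\,|v_i-a|^p-|a|^p\,\bigr|\le p\,2^{p-1}\eta|a|^p .
\]
If $u_i\ne\bar u_i$, this applies both to $a=u_i$ and to $a=\bar u_i$. Summing over these coordinates gives $|g_v(u)-g_v(\bar u)|\le p\,2^p\eta\rho^p$. The same holds for $u'$, and the lemma follows.
\end{proof}

Set
\[
M=2(2\rho/\eta)^p,\qquad\delta=\eta^{2p}/2^{p+1},\qquad\lambda=\lambda(M,\delta,2),\qquad K=\lceil8\lambda M\rceil .
\]
Then $\delta M=(\eta\rho)^p$ and $K\le d\,\eta^{-O(1)}$. Because $K$ is only linear in $d$, we have $K\Phi(K)\le\eta^{-O(d)}$.

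Draw a new sample $R$ of rate $\lambda$, common to all the final clusters. For a point $y$ in a cluster with center $c$, let $\sigma(y)=E(y-c)\cap R$, and give this set the weight $\nrm{y-c}$. For each cluster, store those sets $\sigma(y)$ that have at most $K$ elements in the structure of Theorem~\ref{thm:traces}. A query $q$ routed to this cluster computes $Q=W(q-c)\cap R$. If $|Q|\le K$, it retrieves a lightest point for each trace on $Q$. These points are its \emph{candidates}.

\begin{lemma}\label{lem:inside}
Fix the clusters. Suppose that $q$ is routed to a final cluster containing $x$. With probability at least $1/2$, some candidate $y$ satisfies $\nrm{q-y}^p\le\nrm{q-x}^p+O(\eta\rho^p)$.
\end{lemma}

\begin{proof}
Let $c$ be the center and $v=q-c$. Both $E(x-c)$ and $W(v)$ have measure at most $M$. By Markov's inequality, $|\sigma(x)|\le K$ and $|Q|\le K$, except with probability $1/4$. By Lemma~\ref{lem:net}, except with a further probability $1/4$, the sample meets every set
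\[
Z_y=\bigl(E(x-c)\sd E(y-c)\bigr)\cap W(v),\qquad y\in P,
\]
whose measure exceeds $(\eta\rho)^p$.

Assume all this, and let $y$ be the candidate reported for the trace $\sigma(x)\cap Q$. The sample misses $Z_y$, so Lemma~\ref{lem:window} applies to $x-c$ and $y-c$. Also, $\nrm{y-c}\le\nrm{x-c}$. Therefore
\[
\nrm{q-y}^p=g_v(y-c)+\nrm{y-c}^p\le g_v(x-c)+\nrm{x-c}^p+O(\eta\rho^p),
\]
and $g_v(x-c)+\nrm{x-c}^p=\nrm{q-x}^p$.
\end{proof}

Combining the two stages gives the main result.

\begin{theorem}\label{thm:main}
Fix $1\le p<\infty$. Let $P\subseteq\{-U,\dots,U\}^m$ be a set of $n$ points of VC dimension at most $d$. There is a data structure with overhead
\[
\Lambda=(1/\eps)^{O(d)}\log^{O(1)}(nmU)
\]
that, for any fixed $q\in\RR^m$, returns with high probability a point $y\in P$ with $\nrm{q-y}\le(1+\eps)\min_{x\in P}\nrm{q-x}$.
\end{theorem}

\begin{proof}
For each power of two $r$ with $1/4\le r\le2\Delta/\eps$, build $2^{O(d)}\log n$ independent copies of the two stages, with $\rho=\beta r$. Take $\eta$ to be a small enough constant multiple of $\eps$, so that the error term in Lemma~\ref{lem:inside} is at most $\eps(r/2)^p$. A query returns the nearest of all its candidates, or an arbitrary point of $P$ if it has none.

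Let $x$ be a nearest neighbor of $q$. If $\nrm{q-x}>\Delta/\eps$, every point of $P$ is a valid answer. Otherwise, let $r$ be the least scale with $\nrm{q-x}\le r$. By Lemmas~\ref{lem:cluster} and~\ref{lem:inside}, each copy at this scale has probability $2^{-O(d)}$ of producing a candidate $y$ with
\[
\nrm{q-y}^p\le\nrm{q-x}^p+\eps(r/2)^p .
\]
So, with high probability, some copy does. If $r>1/4$, then $r/2<\nrm{q-x}$, and $y$ is a valid answer. If $r=1/4$, then $\nrm{q-y}\le3/8$. In this case $\nrm{x-y}<1$, and so $y=x$.

There are $O(\log(\Delta/\eps))$ scales, and each copy has $J=O(\log\Delta)$ levels. By Lemma~\ref{lem:impl} in the appendix, the samples, the keys, and the sets $\sigma(y)$ and $Q$ of one copy are handled with overhead $(dJK\log(nm))^{O(1)}$. Theorem~\ref{thm:traces} contributes $(K\Phi(K)\log n)^{O(1)}$, and each copy has at most $\Phi(K)$ candidates to test. As $K\Phi(K)\le(1/\eps)^{O(d)}$, the bound follows.
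\end{proof}

\begin{remark}
If $d$ is not known, use $\log n$ in its place in the sampling rates, take $\rho=\beta r\log n$, and divide $\eta$ by $\log^pn$. Each copy then succeeds with constant probability. Since Theorem~\ref{thm:traces} does not use the value of $d$, the overhead is $(\eps^{-1}\log n)^{O(d)}\log^{O(1)}(nmU)$, where $d$ is the true VC dimension.
\end{remark}

\subsection{Furthest Neighbors, the MST, and Exact Search}

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, $(1+\eps)$-approximate furthest-neighbor queries can be answered with overhead $\Lambda$, and a $(1+\eps)$-approximate MST of $P$ can be computed in $O(\Lambda N)$ expected time. Both results are correct with high probability.
\end{corollary}

\begin{proof}
Fix $c\in P$, and let $\rho_0=\max_{y\in P}\nrm{y-c}$. If $\nrm{q-c}>\rho_0/\eps$, then $c$ is a valid furthest neighbor. Otherwise, let $\rho=2^i\rho_0$, with $i\ge0$ the least integer such that $\nrm{q-c}\le2\rho$. There are $O(\log(1/\eps))$ possible values of $\rho$, and the furthest point $x$ has $\nrm{q-x}\ge\rho/2$. For each value, treat all of $P$ as one final cluster, and negate the weights. The proof of Lemma~\ref{lem:inside} now gives a candidate with $\nrm{q-y}^p\ge\nrm{q-x}^p-O(\eta\rho^p)$. Take $\eta=\Theta(\eps)$, and repeat $O(\log n)$ times.

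For the MST we use Bor\r{u}vka's algorithm with approximate neighbors. Reductions of this type are well known (see \cite{HIM12}). In each round, number the current components. For each bit position and each bit value, build a new structure on the points whose component number has this value in this position, and query it with all the other points. Every component thereby finds an outgoing edge within a factor $1+\eps$ of its cheapest one. Dropping one chosen edge from each directed cycle leaves a rooted forest on the components, with no isolated node. We add its edges to the solution. There are $O(\log n)$ rounds.

To bound the weight, contract the forest from the roots down. When a component $C$ is merged into its parent, it is still a node by itself. From an MST of the current contracted graph, delete the first edge on the path from $C$ to its parent. What remains is a spanning tree after the merge. Thus the optimum drops by at least the cheapest edge leaving $C$, and we pay at most $1+\eps$ times this amount.
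\end{proof}

In Hamming space, when distances are small, the second sample can be omitted. We identify a binary vector with its support.

\begin{theorem}\label{thm:exact}
Let $P\subseteq\{0,1\}^m$ be a set of $n$ points of VC dimension at most $d$, and let $k\ge1$. There is a data structure with overhead $\binom{k+d}{k}^{O(1)}\log^{O(1)}(nm)$ that, for any fixed $q\in\{0,1\}^m$ within distance $k$ of $P$, returns an exact nearest neighbor of $q$ with high probability.
\end{theorem}

\begin{proof}
Let $B=\binom{k+d}k$. This is at least each of $(1+k/d)^d$, $(1+d/k)^k$ and $2^{\min(k,d)}$. Run \texttt{Cluster} with $p=1$ and $\rho=\beta\max(k,d)$. By Lemma~\ref{lem:cluster}, $q$ reaches the cluster of its nearest neighbor $x$ with probability $2^{-O(\min(k,d))}$. So $B^{O(1)}\log n$ copies suffice. Let $c$ be the center of this cluster, and write $y'=y\sd c$. Then $|y'|\le2\rho$, both for the points of the cluster and for $y=q$.

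If $k\ge d$, apply Theorem~\ref{thm:traces} to the sets $y'$, with weights $|y'|$, and query it with $q'$. Since $|q\sd y|=|q'|+|y'|-2|q'\cap y'|$, the lightest point with the same trace as $x$ is a nearest neighbor. Here $\Phi(2\rho)\le(e(1+2\beta k/d))^d\le B^{O(1)}$.

If $k<d$, we use deletion neighborhoods \cite{MF82}. For each set $S$ obtained by deleting at most $k$ elements from some $y'$, store such a point $y$ with the least $|y'|$. The query looks up all the sets obtained by deleting at most $k$ elements from $q'$. One of them is $S=q'\cap x'$, and the point stored there satisfies $|q\sd y|\le|q'|+|y'|-2|S|\le|q\sd x|$. The number of sets per point is at most $(2e\beta d/k)^k\le B^{O(1)}$.
\end{proof}

%----------------------------------------------------------------
\section{Approximation Algorithms for the Crossing Metric}
\label{sec:crossing}

Consider $n$ points and $m$ hyperplanes in $\RR^d$, with no point on a hyperplane. Record for each point its side of each hyperplane. The crossing metric is the Hamming metric on the resulting set $P\subseteq\{0,1\}^m$. Since $d+1$ hyperplanes form fewer than $2^{d+1}$ cells, $P$ has VC dimension at most $d$. However, writing down $P$ takes $nm$ time. As in \cite{HI00}, we access it only through weighted sums.

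In this section $d$ is a constant, $m\le n^{O(1)}$, and $\Ot$ hides factors polynomial in $\log n$ and $1/\eps$.

\begin{defn}
A \emph{pass} over $P$ receives integers $a_1,\dots,a_m$ of $O(\log n)$ bits, and returns $\sum_ia_ix_i$ for every $x\in P$.
\end{defn}

\begin{defn}
A \emph{$(1+\eps)$-hub labeling} assigns to each $x\in P$ a set $L(x)$ of abstract \emph{hubs}, with weights $w(x,h)\ge0$, so that for all $x,y\in P$,
\[
|x\sd y|\le\min_{h\in L(x)\cap L(y)}\bigl(w(x,h)+w(y,h)\bigr)\le(1+\eps)|x\sd y| .
\]
\end{defn}

\begin{lemma}\label{lem:hubs}
For any $n$ binary vectors of VC dimension at most $d$, one can compute with high probability a $(1+\eps)$-hub labeling with $\Ot(1)$ hubs per point, using $\Ot(1)$ passes and $\Ot(n+m)$ additional time.
\end{lemma}

\begin{proof}
A pass with random weights on a set $S$ of coordinates, and zero weights elsewhere, groups the points by their restriction to $S$, with high probability \cite{HI00}. We first use this to give equal vectors a common hub of weight zero.

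Let $r$ range over the powers of two between $1$ and $2m$, and let $c_1$ be a large constant. Put each coordinate in a set $R$ independently, with probability $\nu=\min(1,c_1\log n/(\eps^2r))$. By Chernoff's inequality, with high probability all pairs satisfy
\begin{equation}\label{eq:sample}
\Bigl|\,|(x\sd y)\cap R|/\nu-|x\sd y|\,\Bigr|\le\eps\,(|x\sd y|+r).
\end{equation}
Repeat the following $O(\log n)$ times. Put each coordinate in a set $S$ independently, with probability $1/(2r)$, and group the points by their restriction to $S$. Two points within distance $r$ fall in the same group with probability at least $1/2$. With high probability, every group has diameter $O(r\log n)$. Choose a point $c$ in each group $C$, and let $\sigma(x)=(x\sd c)\cap R$ for $x\in C$. By \eqref{eq:sample}, these sets have at most $K=O(\eps^{-2}\log^2n)$ elements.

We find the sets by standard sparse recovery. Split $R$ at random into $2K^2$ classes. For each class make a pass, with $a_i=i$ on the class and $a_i=0$ elsewhere. With probability at least $3/4$, no class has two elements of $\sigma(x)$. In that case the sums for $x$ and $c$ differ by $\pm i$ on a class that contains $i\in\sigma(x)$, and agree on the other classes. The majority outcome of $O(\log n)$ trials is correct with high probability.

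For each $x\in C$, use Theorem~\ref{thm:traces} to list the traces $T$ of $\{\sigma(y):y\in C\}$ on $\sigma(x)$. For each of them, give $x$ the hub $h=(C,T)$, with weight
\[
w(x,h)=\frac{|\sigma(x)\setminus T|/\nu+\eps r}{1-\eps}.
\]
Groups from different scales or repetitions are regarded as different. As $\Phi(K)=\Ot(1)$, the bounds on size and time hold.

If $x$ and $y$ share the hub $(C,T)$, then $T\subseteq\sigma(x)\cap\sigma(y)$, and so
\[
|\sigma(x)\setminus T|+|\sigma(y)\setminus T|\ge|\sigma(x)\sd\sigma(y)|=|(x\sd y)\cap R| .
\]
By \eqref{eq:sample}, the two weights add up to at least $|x\sd y|$. Now suppose that $r/2<|x\sd y|\le r$. With high probability, some group $C$ at scale $r$ contains both points. The set $T=\sigma(x)\cap\sigma(y)$ is a trace on both $\sigma(x)$ and $\sigma(y)$, and it gives equality above. The two weights of this hub add up to at most $\frac{1+7\eps}{1-\eps}|x\sd y|$. Rescaling $\eps$ completes the proof.
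\end{proof}

For $n$ points and $n$ hyperplanes, a pass amounts, by duality, to $n$ weighted halfspace range-counting queries among $n$ points. This takes $O(n^{2d/(d+1)}\log^{O(1)}n)$ time \cite{Mat93}. We obtain the following.

\begin{theorem}\label{thm:crossing}
Given $n$ points and $n$ hyperplanes in $\RR^d$, for fixed $d\ge2$, one can compute the following for the crossing metric in $\Ot(n^{2d/(d+1)})$ time, with high probability:
\begin{enumerate}
\item[(i)] a $(1+\eps)$-hub labeling with $\Ot(1)$ hubs per point;
\item[(ii)] a data structure that maintains a subset of the points under insertions and deletions, and finds in it a $(1+\eps)$-approximate nearest neighbor of any input point, in $\Ot(1)$ time per operation;
\item[(iii)] a $(1+\eps)$-approximate minimum weight perfect matching between two given halves of the point set.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Lemma~\ref{lem:hubs}. For (ii), keep at each hub $h$ a heap of the current points $x$ with $h\in L(x)$, ordered by $w(x,h)$. A query $q$ inspects the top of the heap at each $h\in L(q)$, and minimizes $w(q,h)+w(x,h)$.

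For (iii), call the two halves red and blue. Round the weights up to multiples of $\eps$. This costs a factor $1+O(\eps)$, since nonzero distances are at least $1$. Direct an edge from each red point to each of its hubs, and to each blue point from each of its hubs. The network has $\Ot(n)$ edges. Compute an integral minimum cost flow that sends one unit from every red point and delivers one unit to every blue point. This takes time almost linear in the number of edges \cite{CKL22}. At each hub, pair the incoming and outgoing units arbitrarily. By the definition of a hub labeling, the matching weighs no more than the flow, and the flow costs at most $1+O(\eps)$ times the optimal matching. Rescale $\eps$.
\end{proof}

\begin{remark}
Geometry was used only to bound the VC dimension and to implement a pass. For explicitly given binary vectors, a pass takes $O(N)$ time. Hence, for fixed $d$ and $\eps$, the matching in (iii) can be computed in $N^{1+o(1)}$ time for any binary vectors of VC dimension $d$.
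\end{remark}

%----------------------------------------------------------------
\section{A Matching Lower Bound}
\label{sec:lower}

The \emph{Orthogonal Vectors Conjecture} (OVC) states that for every $\tau>0$ there is a constant $c$ such that no randomized algorithm can decide, in $O(s^{2-\tau})$ time, whether two sets of $s$ vectors in $\{0,1\}^{c\log s}$ contain an orthogonal pair. It follows from the (randomized) Strong Exponential Time Hypothesis.

\begin{theorem}[\cite{Rub18}]\label{thm:rub}
Assume OVC. For every $\tau>0$ there are $\eps_1>0$ and $c\ge1$ such that the least Hamming distance between two sets of $s$ vectors in $\{0,1\}^{c\log s}$ cannot be $(1+\eps_1)$-approximated in $O(s^{2-\tau})$ time.
\end{theorem}

This already rules out an overhead that is subexponential in $d$ for every $\eps$. To get the base $1/\eps$ as well, we trade VC dimension for accuracy.

\begin{lemma}\label{lem:blocks}
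Let $\ell=bd$ and $m=\ell\,2^b$, for positive integers $b$ and $d$. There are maps $f,g:\{0,1\}^\ell\to\{0,1\}^m$, computable in $O(m)$ time, such that the image of $f$ has VC dimension at most $d$, and for all $x$ and $q$,
\[
|f(x)\sd g(q)|=m/2-\ell+2|x\sd q| .
\]
\end{lemma}

\begin{proof}
Cut each vector into $d$ blocks of length $b$. The new coordinates are the triples $(j,z,i)$ with $1\le j\le d$, $z\in\{0,1\}^b$ and $1\le i\le b$. Such a triple belongs to $f(x)$ if the $j$-th block of $x$ is $z$. It belongs to $g(q)$ if the $j$-th block of $q$ agrees with $z$ in position $i$. Then $|f(x)|=\ell$, $|g(q)|=m/2$, and $|f(x)\cap g(q)|=\ell-|x\sd q|$, which gives the formula. On the image of $f$, two coordinates with the same $j$ are either always equal or never both $1$. So a shattered set has at most one coordinate for each $j$.
\end{proof}

\begin{theorem}\label{thm:lower}
Assume OVC. For all $a\ge1$ and $0<\delta<1$ there are $\gamma,\eps_0>0$ with the following property. For no fixed $\eps\le\eps_0$ is there a $(1+\eps)$-approximate nearest-neighbor data structure that, for all sets of $n$ points in $\{0,1\}^m$ of VC dimension at most $d$, has
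\[
\text{preprocessing time } O\bigl((nm)^a\,\eps^{-\gamma d}\bigr)\quad\text{and query time } O\bigl(n^{1-\delta}m^a\,\eps^{-\gamma d}\bigr).
\]
This holds even for inputs with $d=O(\log n/\log(1/\eps))$, where the constant depends only on $a$ and $\delta$.
\end{theorem}

\begin{proof}
Let $\theta=1/(2a)$ and $\tau=\theta\delta/3\le1/6$. Take $\eps_1$ and $c$ from Theorem~\ref{thm:rub}. Choose $\alpha>0$ so that a Hamming ball of radius $\alpha\ell$ in $\{0,1\}^\ell$ has at most $2^{\ell/(2c)}$ points, for every $\ell$. Set
\[
\gamma=\tau/(3c),\qquad\eps_0=\min\bigl(2^{-6},(\eps_1\alpha)^2\bigr).
\]
Suppose that the data structure exists for some $\eps\le\eps_0$. Let $b=\lfloor\frac12\log(1/\eps)\rfloor$, so that $2^{2b}\le1/\eps\le2^{3b}$.

Let $A,B$ be an instance of Theorem~\ref{thm:rub}. Pad the vectors with fewer than $b$ zeros, so that their length is $\ell=bd$ for an integer $d$. Enumerating the balls of radius $\alpha\ell$ around the points of $B$ takes $s^{3/2}\log^{O(1)}s$ time, and solves the instance if the least distance is at most $\alpha\ell$. So assume that it is larger.

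Split $A$ into groups of $n=\lceil s^\theta\rceil$ points. Build the data structure on the image of each group under the map $f$ of Lemma~\ref{lem:blocks}, and query it with $g(q)$ for every $q\in B$. We repeat $O(\log s)$ times to make all the answers correct. All the new distances are at most $m$. By Lemma~\ref{lem:blocks}, the additive error in the original distances is at most
\[
\eps m/2\le\sqrt\eps\,\ell\le\eps_1\alpha\ell .
\]
We thus obtain a $(1+\eps_1)$-approximation.

Here $m=O(\log s)$ and $\eps^{-\gamma d}\le2^{3\gamma\ell}=O(s^\tau)$. Up to logarithmic factors, the total time is
\[
s^{3/2}+\frac sn\,n^as^\tau+s\cdot\frac sn\,n^{1-\delta}s^\tau=O\bigl(s^{3/2+\tau}+s^{2-2\tau}\bigr)=O(s^{2-2\tau}).
\]
This contradicts Theorem~\ref{thm:rub}. Finally, $d=\ell/b=O(c\log n/(\theta\log(1/\eps)))$.
\end{proof}

In particular, for any $\kappa>0$, a small enough $\eps$ gives hard instances with $d\le\kappa\log n$. This is the threshold stated in the introduction.

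%----------------------------------------------------------------
\section{Conclusions}
\label{sec:conc}

Up to polylogarithmic factors, and assuming OVC, the worst-case overhead of approximate nearest-neighbor search in terms of $\eps$ and the VC dimension is $(1/\eps)^{\Theta(d)}$. For fixed $\eps$, a data set can be polynomially hard only if it shatters $\Omega(\log n)$ coordinates. Some questions remain:
\begin{itemize}
\item What is the right constant in the exponent? We made no attempt to optimize it.
\item Can Theorem~\ref{thm:main} be made deterministic, or fully dynamic, with the same overhead?
\item Har-Peled and Indyk \cite{HI00} asked about the crossing metric of segments and arcs, and about minimum weight triangulation. Our results do not settle these questions. In particular, a shortest path may go around a segment, so the distance is no longer given by sign vectors.
\end{itemize}

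%----------------------------------------------------------------
\appendix
\section{Computing Keys in Time Proportional to the Input}

We supply the implementation details used in Theorem~\ref{thm:main}. Some care is needed because a sparse vector $z$ may be compared with a dense center $c$, and we cannot afford to write down $z-c$.

\begin{lemma}\label{lem:impl}
In one copy of the structure of Section~\ref{sec:ann}, the samples, the keys, and the sets $\sigma(y)$ and $Q$ can be computed with overhead $(dJK\log(nm))^{O(1)}$. The distance from a vector $z$ to a point of $P$ can be computed in $O(\size(z)\log(nm))$ time.
\end{lemma}

\begin{proof}
Store each $y\in P$ as a sorted list of its nonzero entries, together with $\nrm y^p$. Distances are computed from
\[
\nrm{z-y}^p=\nrm y^p+\sum_{i:\,z_i\ne0}\bigl(|z_i-y_i|^p-|y_i|^p\bigr).
\]

At level $j$, keys are computed only for vectors $z$ with $\nrm{z-c}\le2\rho_j$. So we generate $R_j$ only in the range $|t|\le2\rho_j$. There it has $O(d+j)$ points per line in expectation, and we keep them sorted. The center $c$ is determined before $R_j$ is drawn, so the expected length of a key is also $O(d+j)$.

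For each center $c$, precompute the list of the lines on which $E(-c)$ contains a generated point. This takes $O(\size(c))$ binary searches. The centers of one level are distinct points of $P$, so the total is $O(N)$ searches. To compute $E(z-c)\cap R_j$, first search the lines $i$ with $z_i\ne0$. On every other line, $E(z-c)$ agrees with $E(-c)$, so it remains to scan the list of $c$. Each line in this list either has $z_i\ne0$ or contributes a point to the key. Thus the number of searches is at most $\size(z)$ plus the length of the key. The keys of each cluster are stored in a trie.

The sample $R$ is treated in the same way. We generate it in the range $|t|\le2\rho/\eta$, where it has $\lambda M\le K$ points per line in expectation. Each final center has two lists, one for $E(-c)$ and one for $W(-c)$.
\end{proof}

\end{document}
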